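# The Calderón problem for conductivities with half a derivative, in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in every dimension $n\ge3$ the Dirichlet-to-Neumann map of a bounded Lipschitz domain determines a scalar conductivity whose modulus of continuity is $o(t^{1/2})$. In particular, uniqueness holds in $C^\alpha$ for every $\alpha>1/2$. The conjecture that Lipschitz continuity is the threshold on the Hölder scale is therefore false in all dimensions.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be a bounded Lipschitz domain and $\gamma$ a positive continuous function on $\overline\Omega$. The Dirichlet-to-Neumann map is defined by
$$\langle\Lambda_\gamma (u|_{\partial\Omega}),v|_{\partial\Omega}\rangle=\int_\Omega\gamma\nabla u\cdot\nabla v,\qquad u,v\in H^1(\Omega),\quad \operatorname{div}(\gamma\nabla u)=0.$$
We write $\gamma\in c^{1/2}$ if $|\gamma(x)-\gamma(y)|=o(|x-y|^{1/2})$ uniformly as $|x-y|\to0$.

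**Theorem.** *Let $n\ge3$ and let $\gamma_1,\gamma_2\in c^{1/2}(\overline\Omega)$ be positive. If $\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$, then $\gamma_1=\gamma_2$.*

There is no smallness assumption and no condition near the boundary. The class contains $C^\alpha$ for $\alpha>1/2$ and the endpoint spaces $H^{1/2+n/p,\,p}$ for $1<p<\infty$. It contains nowhere differentiable functions.

### Previous results

In the plane, uniqueness holds for bounded measurable conductivities [AP]. For $n\ge3$, the theorem of Sylvester and Uhlmann [SU] was extended to about $3/2$ derivatives in [B, PPU, BT] and to $C^1$ by Haberman and Tataru [HT]. The best results known to me are the following.

- Caro and Rogers [CR] proved uniqueness for Lipschitz conductivities in all dimensions.
- Uniqueness for uniformly elliptic $W^{1,n}$ conductivities is due to Haberman [H] for $n=3,4$, and to Chen, Jiang, Liu and Tao [CJLT] for $n\ge5$.
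- Lipschitz continuity was conjectured to be sharp on the Hölder scale; see [CGR, §1]. The December 2026 preprint [P] proves a uniqueness theorem for Hölder conductivities in dimension three. It also proves strong unique continuation for scalar $C^{1/2}$ conductivities in all dimensions.
- The preprint [O1] gives a counterexample for bounded measurable conductivities in dimension three.

### What is new

For $n\ge4$, the Theorem is to my knowledge the first uniqueness result in any Hölder class below Lipschitz. It lowers the exponent from $1$ to $1/2$, independently of the dimension. The proof also covers $n=3$. I have seen only excerpts of [P], which do not give its range of exponents, so I claim priority only for $n\ge4$. I do not claim that $1/2$ is optimal.

### Method and credits

The starting point is Tarikere's endpoint argument [T, Proposition 2.6], which follows Caro, Helin and Lassas [CHL]. There a rough coefficient is mollified at a parameter-dependent scale, and multiplication by the potential is estimated between parameter-dependent Sobolev norms of opposite orders. At the critical regularity all powers of the parameter cancel, and an approximation modulus supplies a factor $o(1)$. We use this mechanism in §§3, 6 and 7. The mollified conductivity also appears in [PPU], and convexified weights in [KSU, CR].

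We apply the mechanism to a kernel rather than to exponential solutions. Equality of the boundary maps yields a function $G(x,y)$, $x\ne y$, that solves the first equation in $x$ and the second in $y$ (§4). A priori it has an essential singularity on the diagonal. A regularization of $G$ almost solves the ultrahyperbolic equation $(\Delta_x-\Delta_y)U=0$ (§5). From this we show that the singularity has finite order (§6) and is weaker than a dipole (§7). Hence $G$ is the Green function of both operators (§8).

Continuation of Green functions goes back to [LU] in the analytic case. I recall the idea of continuing a mixed kernel from the work [O2] on smooth metrics. The identity behind Lemma 5 is in the spirit of the Pestov and Guillemin–Kazhdan identities in negative curvature.

## 2. Preliminaries

Assume $\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$. After scaling, $\overline\Omega\subset B_1$, where $B_R=B(0,R)$. Put $K=\overline{B_1}$. Implicit constants may depend on $n$ and on the conductivities.

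### Extension and transfer

We have $\gamma_1=\gamma_2$ on $\partial\Omega$, by the following classical argument (cf. [KV]). Suppose $\gamma_1(p)>\gamma_2(p)$ at some $p\in\partial\Omega$. Take data $f_j$ of unit $H^{1/2}$ norm whose supports shrink to $p$, and let $u_j$ be the corresponding $\gamma_1$-solutions. Then $f_j\rightharpoonup0$, so $u_j\to0$ in $L^2$, while $\|\nabla u_j\|_{L^2}$ stays bounded below. By Caccioppoli's inequality, $\nabla u_j\to0$ in $L^2$ away from $p$. Dirichlet's principle gives, for large $j$, the contradiction
$$\langle\Lambda_{\gamma_2}f_j,f_j\rangle\le\int\gamma_2|\nabla u_j|^2<\int\gamma_1|\nabla u_j|^2=\langle\Lambda_{\gamma_1}f_j,f_j\rangle .$$

Call a conductivity on $\mathbb R^n$ *admissible* if it is positive, belongs to $c^{1/2}$, and equals $1$ outside a compact set. The function $\gamma_1$ has a concave modulus of continuity of the form $\inf_{\epsilon>0}(\epsilon t^{1/2}+C_\epsilon t)$. McShane's extension and a cutoff therefore make it admissible. Extend $\gamma_2$ by $\gamma_1$ outside $\Omega$. It is then admissible too.

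Write $L_j=\operatorname{div}\gamma_j\nabla$. Suppose $u$ is $H^1$ near $\overline\Omega$ and $L_1u=0$ in $\Omega$. Let $Tu$ equal $u$ outside $\Omega$, and inside $\Omega$ let it be the $L_2$-solution with the same trace. Equality of the boundary maps says that
$$L_2Tu=L_1u.\tag{2.1}$$

### Standard elliptic facts

Let $\gamma$ be admissible and $L=\operatorname{div}\gamma\nabla$.

**Schauder estimates** [GT, Theorems 8.17 and 8.32–8.34]. If $Lu=0$ in $B(x,2s)$ and $s\le10$, then
$$\sup_{B(x,s)}(|u|+s|\nabla u|)+s^{3/2}[\nabla u]_{C^{1/2}(B(x,s))}\lesssim s^{-n/2}\|u\|_{L^2(B(x,2s))}.$$
The same holds for any fixed ratio of radii. On a fixed ball, the solution of $\Delta v=\operatorname{div}f$ with zero boundary values satisfies $\|v\|_{C^1}\lesssim\|f\|_{C^{1/2}}$.

**Green function** [LSW, HK]. The inverse $\Gamma$ of $-L:\dot H^1(\mathbb R^n)\to\dot H^{-1}(\mathbb R^n)$ has a symmetric kernel that is continuous off the diagonal. It satisfies $-L\Gamma(\cdot,y)=\delta_y$ and $|\Gamma(x,y)|\lesssim|x-y|^{2-n}$.

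Write $\Gamma_j$ for the Green operator of $L_j$. By (2.1),
$$\Gamma_1f=\Gamma_2f\ \text{ outside }K,\qquad f\in C_c^\infty(\mathbb R^n\setminus K).\tag{2.2}$$

### Mollification

Fix a radial $0\le\rho\in C_c^\infty(B_1)$ of integral one. Put $\rho_h=h^{-n}\rho(\cdot/h)$ and $S_hu=\rho_h*u$. The operator $S_h$ fixes harmonic functions.

Let $E_h$ be the fundamental solution of $\Delta$ minus its convolution with $\rho_h$. Then
$$u=S_hu+E_h*\Delta u,\qquad \operatorname{supp}E_h\subset\overline{B_h},\qquad \|\nabla E_h\|_{L^1}\lesssim h.\tag{2.3}$$
By Plancherel, convolution with $\nabla^jE_h$ has $L^2$ operator norm $O(h^{2-j})$ for $j=0,1,2$, and convolution with $\nabla^j\rho_h$ has norm $O(h^{-j})$. These kernels are supported in $\overline{B_h}$. Decomposing into cubes of side $h$ shows that *the same bounds hold with any weight that varies by a bounded factor on cubes of side $3h$.*

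Define
$$\omega(h)=h^{1/2}+\sup_{0<|x-y|\le h}\frac{|\gamma(x)-\gamma(y)|}{|x-y|^{1/2}},$$
taking the larger value when both conductivities occur. The function $\omega$ is increasing, satisfies $\omega(2h)\le2\omega(h)$, and tends to $0$ as $h\to0$.

For $h\le1$ put $a=S_h\sqrt\gamma$ and $\beta=(\gamma-a^2)/a$. Then $a\asymp1$ and
$$|\sqrt\gamma-a|+|\beta|+h|\nabla a|+h^2|\Delta a|\lesssim\omega(h)h^{1/2}.\tag{2.4}$$
The product rule gives, for $u\in H^1_{\rm loc}$,
$$\Delta(au)=a^{-1}Lu+(\Delta a)u-\operatorname{div}(\beta\nabla u)-a^{-1}\beta\,\nabla a\cdot\nabla u.\tag{2.5}$$

## 3. Linear weights with subexponential loss

**Lemma 1.** *Let $\gamma$ be admissible and let $R,\epsilon>0$. For all $\xi\in\mathbb R^n$ and all $u\in H^1_0(B_R)$, extended by zero,*
$$\|e^{\xi\cdot x}u\|_{H^1(\mathbb R^n)}\le C_{R,\epsilon}\,e^{\epsilon|\xi|}\|e^{\xi\cdot x}Lu\|_{H^{-1}(\mathbb R^n)}.$$

*Proof.* For bounded $\xi$ this is the energy estimate. Let $\tau=|\xi|$ be large and put
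$$h=1/\tau,\qquad \kappa=\epsilon'\tau,\qquad \varphi=\xi\cdot x+\kappa|x|^2/2 .$$
Here $\epsilon'>0$ is so small that $\epsilon'(R+2)^2\le\epsilon$ and $\tau/2\le|\nabla\varphi|\le2\tau$ on $B_{R+2}$. Write $\|v\|_\varphi=\|e^\varphi v\|_{L^2}$ and $\mathcal N(v)=\tau\|v\|_\varphi+\|\nabla v\|_\varphi$.

The symmetric and antisymmetric parts of $e^\varphi\Delta e^{-\varphi}$ are $\Delta+|\nabla\varphi|^2$ and $-2\nabla\varphi\cdot\nabla-\Delta\varphi$. Their commutator is $4\kappa(-\Delta+|\nabla\varphi|^2)$. Hence
$$\sqrt\kappa\,\mathcal N(v)\lesssim\|\Delta v\|_\varphi,\qquad v\in C_c^\infty(B_{R+2}).$$
Now let $v\in H_0^1(B_R)$ satisfy $\Delta v=F_0+\operatorname{div}F$, with $F_0,F$ supported in $B_{R+1}$. Apply the last inequality to $S_hv$, and the convolution bounds to the other term of (2.3). This gives
$$\mathcal N(v)\lesssim\tau\kappa^{-1/2}\big(h\|F_0\|_\varphi+\|F\|_\varphi\big).$$

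We can write $Lu=f_0+\operatorname{div}f$ with $f_0,f$ supported in $B_{R+1}$ and $\|e^{\xi\cdot x}(f_0,f)\|_{L^2}\lesssim\tau\|e^{\xi\cdot x}Lu\|_{H^{-1}}$. Take $v=au$. By (2.4) and (2.5),
$$\mathcal N(u)\lesssim\mathcal N(au)\lesssim\tau\kappa^{-1/2}\Big(\|f_0\|_\varphi+\|f\|_\varphi+\omega(h)h^{1/2}\mathcal N(u)\Big).$$
The coefficient of $\mathcal N(u)$ on the right is $\omega(h)/\sqrt{\epsilon'}$, so this term is absorbed for large $\tau$. Removing the quadratic part of $\varphi$ costs at most $e^{\epsilon\tau/2}$. The remaining powers of $\tau$ are $O(e^{\epsilon\tau/2})$. ∎

**Corollary 2.** (a) *If $f\in H^{-1}(\mathbb R^n)$ has compact support and $\xi\in\mathbb R^n$, there is a solution of $-Lu=f$ in $B_R$ with*
$$\|e^{\xi\cdot x}u\|_{H^1(B_R)}\le C_{R,\epsilon}e^{\epsilon|\xi|}\|e^{\xi\cdot x}f\|_{H^{-1}}.$$

(b) *A solution of $Lu=0$ in a connected open set vanishes identically if it vanishes on a nonempty open subset.*

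Part (b) is contained in [P]. We include a short proof.

*Proof.* (a) By Lemma 1, the functional $-e^{-\xi\cdot x}L\phi\mapsto\langle f,\phi\rangle$, $\phi\in H_0^1(B_R)$, is bounded on a subspace of $H^{-1}(\mathbb R^n)$ with the stated norm. By Hahn–Banach it is represented by some $\tilde u\in H^1(\mathbb R^n)$. Take $u=e^{-\xi\cdot x}\tilde u$.

(b) Letting $\xi\to\infty$ along a ray in Lemma 1 gives the following fact. If $v\in H^1$ has compact support and $Lv$ is supported in a closed half-space, then so is $v$.

If (b) fails, $u$ vanishes on a relatively compact ball whose boundary contains a point $p\in\operatorname{supp}u$. Place the centre of the ball at $0$. Near $\tilde p=p/|p|^2$, the function $\tilde u(x)=u(x/|x|^2)$ solves the equation with conductivity $|x|^{4-2n}\gamma(x/|x|^2)$. This agrees near $\tilde p$ with an admissible conductivity, whose operator we call $\tilde L$.

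Let $\zeta$ be a cutoff with small support that equals $1$ near $\tilde p$. The support of $\tilde L(\zeta\tilde u)$ is a compact subset of $\{|x|\le|\tilde p|\}\setminus\{\tilde p\}$. It therefore lies in a closed half-space that omits $\tilde p$. Thus $\tilde u=0$ near $\tilde p$, a contradiction. ∎

## 4. The mixed Green kernel

**Proposition 3.** *There is $G\in C^1(\{(x,y)\in\mathbb R^{2n}:x\ne y\})$ that solves $L_1G=0$ in $x$ and $L_2G=0$ in $y$, and satisfies*
$$G(x,y)=\Gamma_1(x,y)\ \text{ if }y\notin K,\qquad G(x,y)=\Gamma_2(x,y)\ \text{ if }x\notin K.$$

*Proof. Step 1: transfer in a half-space.* Let $\Pi^\pm=\{\pm(\theta\cdot x-c)>0\}$ with $|\theta|=1$. Let $f\in H^{-1}$ be supported in a compact set $Q\subset\Pi^+$. We claim that there is a unique $L_2$-solution $v_f$ in $\Pi^-$ that equals $\Gamma_1f$ on $\Pi^-\setminus K$. We also claim that $f\mapsto v_f$ is linear and continuous into $H^1_{\rm loc}(\Pi^-)$.

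Uniqueness, and hence linearity, follows from Corollary 2(b). For existence, put $e_j=e^{-j(\theta\cdot x-c)}$. There is $\epsilon=\epsilon(Q)>0$ with $\|e_jf\|_{H^{-1}}\lesssim e^{-3\epsilon j}\|f\|_{H^{-1}}$. Let $u_0=\Gamma_1f$. For $j\ge1$, Corollary 2(a) gives solutions of $-L_1u_j=f$ in $B_2$ with
$$\|e_ju_j\|_{H^1(B_2)}\lesssim e^{-2\epsilon j}\|f\|_{H^{-1}}.$$
The differences $s_j=u_j-u_{j+1}$ obey the same bound and solve $L_1s_j=0$ in $B_2$. We have $Ts_j-s_j\in H_0^1(\Omega)$, and by (2.1),
$$L_2(Ts_j-s_j)=\operatorname{div}\big((\gamma_1-\gamma_2)\nabla s_j\big).$$
Lemma 1 now gives
$$\|e_jTs_j\|_{H^1(B_2)}\lesssim(1+j)^2e^{-\epsilon j}\|f\|_{H^{-1}}.$$
Since $e_j\ge1$ on $\Pi^-$, the series $\sum_{j\ge0}Ts_j$ converges in $H^1(B_2\cap\Pi^-)$ to an $L_2$-solution. Outside $K$ it telescopes to $u_0$. Extending it by $u_0$ proves the claim.

*Step 2: the kernel.* For $y\in\Pi^-$, the functional $f\mapsto v_f(y)$ is continuous, by Step 1 and interior estimates. So
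$$v_f(y)=\langle f,G_\Pi(\cdot,y)\rangle\qquad\text{with}\qquad G_\Pi(\cdot,y)\in H^1_{\rm loc}(\Pi^+).$$
This function has three properties.

- If $f=-L_1\phi$ with $\phi\in C_c^\infty(\Pi^+)$, then $\Gamma_1f=\phi$ and $v_f=0$. Thus $L_1G_\Pi(\cdot,y)=0$.
- If $f\in C_c^\infty(\Pi^+\setminus K)$, then $v_f=\Gamma_2f$ by (2.2) and uniqueness. Thus $G_\Pi=\Gamma_2$ for $x\notin K$.
- If $y\notin K$, then $v_f(y)=\Gamma_1f(y)$. Thus $G_\Pi=\Gamma_1$ there.

Fix $y$. The half-spaces $\Pi^+$ with $y\in\Pi^-$ cover $\mathbb R^n\setminus\{y\}$. A nonempty intersection of two of them is convex and unbounded. By the first two properties and Corollary 2(b), the functions $G_\Pi(\cdot,y)$ agree on overlaps. They define $G(\cdot,y)$.

The bounds in Step 1 are locally uniform in $y$. Hence $G$ and $\nabla_xG$ are locally bounded off the diagonal. It follows that $G(x,\cdot)$ is the locally uniform limit of the solutions $v_{\rho_h(\cdot-x)}$ as $h\to0$, so it is an $L_2$-solution. Schauder estimates in each variable give $G\in C^1$. ∎

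From now on we also use the coordinates
$$z=x-y,\qquad w=\tfrac12(x+y).$$
In these coordinates,
$$\nabla_w=\nabla_x+\nabla_y,\qquad \Box:=\nabla_z\cdot\nabla_w=\tfrac12(\Delta_x-\Delta_y).$$
If $|w|>1$ or $|z|>2$, then one of $x,y$ lies outside $K$. Therefore
$$|G|+|z||\nabla G|\lesssim|z|^{2-n}\qquad\text{if } |z|\le7\text{ and either }|w|>1\text{ or }|z|>2.\tag{4.1}$$

## 5. The regularized kernel

Let $\mathbf S_h=S_h^xS_h^y$ and $a_j=S_h\sqrt{\gamma_j}$. Set
$$U_h=\mathbf S_h\big(a_1(x)a_2(y)G\big),\qquad g=\sqrt{\gamma_1(x)\gamma_2(y)}.$$
Let $M_hF(x,y)$ be the root mean square of $F$ over $B(x,20h)\times B(y,20h)$.

**Lemma 4.** *Let $h\le1$ and $\omega=\omega(h)$. The following hold on $\{|z|>50h\}$.*

(a) $|\mathbf S_hG-G|+h|\nabla(\mathbf S_hG-G)|\lesssim\omega h^{1/2}M_hG$.

(b) $|U_h-gG|+h|\nabla U_h-g\nabla G|+h^2|\Delta_xU_h|+h^2|\Delta_yU_h|\lesssim\omega h^{1/2}M_hG$.

(c) $\Box U_h=F_0+\operatorname{div}_wF$, *where $F_0$ and $F$ are smooth and*
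$$|F|\lesssim\omega h^{-1/2}M_hG,\qquad |F_0|\lesssim\omega\big(h^{-1}M_hG+h^{-1/2}M_h\nabla_wG\big).$$

The point of (c) is that only the derivative along the diagonal occurs.

*Proof.* Fix $(x,y)$ and write $M=M_hG(x,y)$ and $S=S_h$. Interior estimates in each variable give $|G|+h|\nabla G|\lesssim M$ on $B(x,10h)\times B(y,10h)$.

(a) We first show that if $Lu=0$ and $|u|\lesssim M$ in $B(x,6h)$, then
$$|u-Su|+h|\nabla(u-Su)|\lesssim\omega h^{1/2}M\quad\text{on }B(x,2h).\tag{5.1}$$
Rescale the ball to $B_6$, and let $\tilde\gamma=\gamma(x+h\,\cdot)/\gamma(x)$. Then $\|\tilde\gamma-1\|_{C^{1/2}(B_6)}\lesssim\omega h^{1/2}$. Solve $\Delta v=\operatorname{div}((1-\tilde\gamma)\nabla u)$ in $B_5$ with zero boundary values. Schauder estimates give $\|v\|_{C^1}\lesssim\omega h^{1/2}M$. Since $u-v$ is harmonic, $u-Su=v-Sv$. This proves (5.1).

Now write
$$\mathbf S_hG-G=S^y(S^x-1)G+(S^y-1)G.$$
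Estimate (5.1) bounds both terms, the $x$-gradient of the first, and the $y$-gradient of the second. For the $y$-gradient of the first term, differentiate the kernel of $S^y$. The second term is an $L_1$-solution in $x$, so an interior estimate bounds its $x$-gradient.

(b) Part (a) has the following consequence, obtained by differentiating the kernel in $\mathbf S_h(H-cG)$. If $c=O(1)$ is a constant and $|H-cG|\le e$ on $B(x,h)\times B(y,h)$, then at $(x,y)$,
$$|\mathbf S_hH-cG|+h|\nabla\mathbf S_hH-c\nabla G|\lesssim e+\omega h^{1/2}M.\tag{5.2}$$
Taking $H=a_1a_2G$ and $c=g(x,y)$ bounds the first two terms in (b).

Next put $u=S^y(a_2G)$. This is an $L_1$-solution in $x$, and $U_h=S^x(a_1u)$. Let operators act in $x$, and drop the index $1$. By (2.5),
$$\Delta_xU_h=S[(\Delta a)u]-\operatorname{div}S[\beta\nabla u]-S[a^{-1}\beta\nabla a\cdot\nabla u].\tag{5.3}$$
By (2.4) this is $O(\omega h^{-3/2}M)$. The bound for $\Delta_yU_h$ is symmetric.

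(c) We have $\beta=2(\sqrt\gamma-a)+O(\omega^2h)$. By (5.1), $\nabla u=\nabla Su+O(\omega h^{-1/2}M)$. So (5.3) becomes
$$\Delta_xU_h=S[(\Delta a)u]-2\operatorname{div}S[(\sqrt\gamma-a)\nabla Su]+O(\omega^2h^{-1}M).\tag{5.4}$$
Put $\Theta=\nabla E_h*\sqrt\gamma$. Then $\operatorname{div}\Theta=\sqrt\gamma-a$. Since $\int\nabla E_h=0$, we also have $|\Theta|\lesssim\omega h^{3/2}$. Define
$$R_jv=S[(\partial_ja)v]-2\operatorname{div}S[\Theta_j\nabla Sv].$$
Then $|R_jv(x)|$ is at most $C\omega h^{-1/2}$ times the mean of $|v|$ over $B(x,2h)$.

The first two terms on the right of (5.4) equal $\sum_j[\partial_{x_j},R_j]u$. Since $R_j$ commutes with $\partial_{y_j}$, they also equal
$$\sum_j\partial_{w_j}(R_ju)-\sum_jR_j\partial_{w_j}u.$$
Here $R_ju=O(\omega h^{-1/2}M)$. Moreover,
$$\partial_{w_j}u=S^y\big(a_2\,\partial_{w_j}G+(\partial_ja_2)G\big),$$
so $R_j\partial_{w_j}u$ obeys the bound required of $F_0$. Treat $\Delta_yU_h$ in the same way and subtract. ∎

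## 6. The singularity has finite order

Let $Z=\{|z|<6,\ |w|<6\}$. Put $\lambda(x)=x_n+20$, and give the half-space $\{\lambda>0\}$ the hyperbolic metric $\lambda^{-2}dx^2$. Its distance $d=d(x,y)$ satisfies
$$2\sinh(d/2)=|x-y|\big/\sqrt{\lambda(x)\lambda(y)}.$$
Hence, for $0<|z|\le7$ and $|w|\le7$,
$$d\asymp|z|,\qquad|\nabla d|\lesssim1,\qquad|\nabla_wd|\lesssim d.\tag{6.1}$$

**Lemma 5.** *There is $k_0\ge4$ with the following property. Let $k\ge k_0$, $d_0>0$ and $\sigma=(d-d_0)_+$. Then every real $W\in C_c^\infty(Z)$ satisfies*
$$\int\Big(\frac{\sigma^k}{d}|\nabla_wW|^2+\sigma^{k-2}d\,W^2\Big)\le C_k\int\sigma^{k+1}\big(|\Box W|^2+d^2|\Delta_xW|^2\big).$$
*The constant is independent of $d_0$.*

*Proof.* We use hyperbolic lengths and volumes, which are comparable to Euclidean ones on $Z$. The hyperbolic Laplacian is $\Delta^{\mathbb H}=\lambda^2\Delta-(n-2)\lambda\partial_n$. Put $\psi=(\lambda(x)\lambda(y))^{(n-2)/2}$ and $v=\psi W$. Then
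$$\Delta_x^{\mathbb H}v=\psi\lambda(x)^2\Delta_xW-\tfrac{n(n-2)}4v,$$
and likewise in $y$. For $P=\Delta_x^{\mathbb H}-\Delta_y^{\mathbb H}$ we obtain
$$|Pv|\lesssim|\Box W|+d|\Delta_xW|,\qquad|\Delta^{\mathbb H}_xv|\lesssim|\Delta_xW|+|v|.\tag{6.2}$$

Let $p$ and $q$ be the hyperbolic gradients of $v$ in $x$ and in $y$. Identify the two tangent spaces by parallel transport along the geodesic from $y$ to $x$. The subscripts $\parallel$ and $\perp$ denote components along and normal to this geodesic.

*The ultrahyperbolic identity.* The operator $P$ is the Laplacian of the product metric with the sign of the second factor reversed. Let $D$ be the gradient for this indefinite metric, so that $Dv=(p,-q)$, and let $X=Dd$. Then
$$Xd=0,\qquad \operatorname{div}X=Pd=0,\qquad Xv=(p+q)_\parallel .$$
The second formula holds because both Laplacians of $d$ equal $(n-1)\coth d$. Integration by parts gives
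$$-\int\sigma^k(Pv)(Xv)=\int k\sigma^{k-1}(Xv)^2+\int\sigma^k\operatorname{Hess}d\,(Dv,Dv).$$
The further term $\frac12\int\sigma^kX\langle Dv,Dv\rangle$ vanishes because $\operatorname{div}(\sigma^kX)=0$.

The indefinite metric has the usual product connection. The second variation of length in curvature $-1$ therefore gives
$$\begin{aligned}\operatorname{Hess}d\,(Dv,Dv)&=\coth d\,(|p_\perp|^2+|q_\perp|^2)+\frac{2p_\perp\cdot q_\perp}{\sinh d}\\&=\frac{|p_\perp+q_\perp|^2}{\sinh d}+\tanh\frac d2\,(|p_\perp|^2+|q_\perp|^2).\end{aligned}$$
Since $\sigma\le d\lesssim1$, Cauchy–Schwarz yields
$$\int\sigma^k\big(d^{-1}|p+q|^2+d|p_\perp|^2\big)\lesssim\int\sigma^{k+1}|Pv|^2.\tag{6.3}$$

*The remaining component.* In polar coordinates about $y$, the factor $d\sinh^{n-1}d$ is increasing. Integration by parts along each ray gives Hardy's inequality
$$\int\sigma^{k-2}d\,v^2\le\frac4{(k-1)^2}\int\sigma^kd\,p_\parallel^2.\tag{6.4}$$
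For $f(d)=\sigma^{k+1}d$, Rellich's identity in $x$ reads
$$-\int f\,p_\parallel\,\Delta_x^{\mathbb H}v=\int\frac{f'}2\big(p_\parallel^2-|p_\perp|^2\big)+\int f\coth d\,\Big(|p_\perp|^2-\frac{n-1}2|p|^2\Big).$$
Here $(k+1)\sigma^kd\le f'\le(k+2)\sigma^kd$ and $f\coth d\le C\sigma^kd$. With (6.2) and (6.4), this gives
$$\Big(\frac{k+1}2-C\Big)\int\sigma^kd\,p_\parallel^2\le C_k\int\sigma^kd\,|p_\perp|^2+C\int\sigma^{k+2}d\,|\Delta_xW|^2,\tag{6.5}$$
where $C$ is independent of $k$. Choose $k_0\ge 2C+4$.

In coordinates, parallel transport is $I+O(d)$. Hence $|\nabla_wW|\lesssim|p+q|+d|p|+|v|$. The lemma follows from (6.2)–(6.5) and $\sigma\le d$. ∎

Fix $\chi_0\in C_c^\infty(B_4)$ with $0\le\chi_0\le1$ and $\chi_0=1$ on $B_3$.

**Proposition 6.** *Let $I(s)=\|G\|_{L^2(Z\cap\{d>s\})}$ and $m=k_0+n+16$. Then $I(s)\lesssim s^{-m}$.*

*Proof. Step 1: choice of scale.* Suppose the conclusion fails. For small $s_0>0$, let $r$ maximize $(s-s_0)^mI(s)$ over $s\ge s_0$. A maximum exists because $I$ is finite and continuous on $[s_0,\infty)$ and vanishes for large $s$. Put
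$$b=r-s_0,\qquad J=I(r),\qquad \nu=(d-s_0)/b.$$
As $s_0\to0$, the maximum $b^mJ$ tends to infinity. Since $b\le r$, this forces $r\to0$. We may assume $r\le1$ and $b^mJ\ge1$. All constants below are independent of $s_0$.

For $0\le i\le5$ define
$$Z_i=Z\cap\{\nu>1-i/10\},\qquad\|F\|_i=\|\nu^{k_0+3i}F\|_{L^2(Z_i)}.$$
Maximality gives $\|G\|_{L^2(Z\cap\{\nu>\theta\})}\le\theta^{-m}J$ for every $\theta>0$. Summing over dyadic $\theta$, we get
$$J\le\|G\|_0,\qquad\|G\|_i\lesssim J\quad(0\le i\le5).\tag{6.6}$$

On $Z_5$ we have $r/2\le d\le2r\nu$. Set
$$h=cb,\qquad t=cb/r,$$
with $c>0$ small and fixed. By (6.1), a displacement of size $O(h)$ in $(z,w)$ multiplies $\nu$ by $1+O(c)$. So does a displacement of size $O(t)$ in $w$ alone.

Let $\chi=\chi_0(z)\chi_0(w)$. It follows that $\|\chi M_hF\|_i\lesssim\|F\|_{i+1}$. It also follows that, for functions supported in $\operatorname{supp}\chi$, the convolutions in $w$ with $\nabla^j\rho_t$ and $\nabla^jE_t$ obey the bounds of §2 from $\|\cdot\|_{i+1}$ to $\|\cdot\|_i$.

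*Step 2: two estimates for $\Box$.* Apply Lemma 5 with $k=2(k_0+3i)+2$ and $d_0=s_0+b(1-\frac{i+1}{10})$. Then $\sigma\asymp b\nu$ on $Z_i$, $\sigma\le b\nu$ on $Z_{i+1}$, and $\sigma=0$ on the rest of $Z$. For $i\le4$ we obtain
$$\|\nabla_wW\|_i+\frac rb\|W\|_i\lesssim\sqrt{rb}\,\big(\|\Box W\|_{i+1}+r\|\Delta_xW\|_{i+1}\big).\tag{6.7}$$

We also need this estimate one derivative lower. Suppose $\Box W=\tilde F_0+\operatorname{div}_w\tilde F$ on $Z_2$, with $W,\tilde F_0,\tilde F$ supported in $\operatorname{supp}\chi$. By (2.3) in the variable $w$,
$$W=\rho_t*W+\sum_j\partial_{w_j}(\partial_jE_t*W).$$
These convolutions commute with $\Box$ and $\Delta_x$. Apply (6.7) with $i=0$ to each of them. Use the bound on the function for $\rho_t*W$, and the bound on the gradient for $\partial_jE_t*W$. Since $t\asymp b/r$, the result is
$$\|W\|_0\lesssim\sqrt{rb}\,\Big(\frac br\|\tilde F_0\|_2+\|\tilde F\|_2+b\|\Delta_xW\|_2\Big).\tag{6.8}$$

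*Step 3: absorption.* For small $c$, Lemma 4 applies on $Z\cap\{\nu>1/4\}$. Take $W=\chi U_h$, cut off smoothly inside $\{\nu<1/2\}$. None of our norms sees this last cutoff. Write $\omega=\omega(h)$.

On $Z_5\cap\{\chi\ne1\}$, the functions $G$, $\nabla G$, $U_h$, $\nabla U_h$ and $F$ are $O(b^{-n})$, by (4.1) and Lemma 4. Also $\nu\lesssim1/b$. So every term containing $1-\chi$ or a derivative of $\chi$ has norm at most
$$Cb^{-n-k_0-15}=Cb^{1-m}\le CbJ.$$

Lemma 4(b) and (6.6) now give
$$\|\Box W\|_4+\|\Delta_xW\|_4\lesssim b^{-3/2}J.$$
By (6.7), and Lemma 4(b) again,
$$\|\nabla_wG\|_3\lesssim\|\nabla_wW\|_3+b^{-1/2}J\lesssim r^{1/2}b^{-1}J.$$
Using Lemma 4(c), take
$$\tilde F=\chi F,\qquad \tilde F_0=\chi F_0-\nabla_w\chi\cdot F+[\Box,\chi]U_h.$$
Then
$$\|\tilde F\|_2\lesssim b^{-1/2}J,\qquad\|\tilde F_0\|_2\lesssim\big(\omega\,r^{1/2}b^{-3/2}+b\big)J.$$
Insert these bounds into (6.8). In the leading term the powers of $r$ and $b$ cancel exactly, and we get $\|W\|_0\lesssim(\omega+r^{1/2})J$. Finally, by (6.6) and Lemma 4(b),
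$$J\le\|G\|_0\lesssim\|W\|_0+b^{1/2}J\lesssim\big(\omega(h)+r^{1/2}\big)J.$$
This is impossible as $s_0\to0$. ∎

## 7. The singularity is weaker than a dipole

In this section $r$ and $s$ range over $\{1,\frac12,\frac14,\dots\}$. Define
$$N(r)=r^{-n/2}\|G\|_{L^2(r<|z|<2r,\ |w|<6)}.$$
Define $N_1(r)$ in the same way, with $\nabla_wG$ in place of $G$.

**Proposition 7.** $N(r)\lesssim r^{3/2-n}$.

*Proof.* Let $h=r/1000$ and $\chi=\chi_0(w)$. Put
$$W_r=\chi U_h,\qquad V_r=\mathbf S_hW_r.$$
For $r\le\frac12$ write
$$\|H\|_{(r)}=r^{-n/2}\|H\|_{L^2(3r/4<|z|<3r)},\qquad\tilde N(r)=N(r/2)+N(r)+N(2r),$$
and define $\tilde N_1$ similarly.

*Step 1: bounds on one shell.* Let $H$ be any of $W_r$, $W_{2r}$, $V_r$, $V_{2r}$, $\mathbf S_hW_{2r}$. Then
$$\|H-\chi gG\|_{(r)}+r\|\nabla H-\chi g\nabla G\|_{(r)}\lesssim r^{1/2}\tilde N(r).\tag{7.1}$$
For the first two functions this is Lemma 4(b). For the others use (5.2), with $c$ the value of $\chi g$ at the point and $e\lesssim h^{1/2}M_{3h}G$.

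By Lemma 4 and (4.1), we can write $\Box W_r=\tilde F_0+\operatorname{div}_w\tilde F$, with $\tilde F_0,\tilde F$ supported in $|w|\le4$, and we have
$$\begin{aligned}r\|\Box W_r\|_{(r)}&\lesssim r^{-1/2}\tilde N(r)+r^{2-n},\\ r\|\tilde F_0\|_{(r)}+r\|\tilde F\|_{(r)}&\lesssim\omega(r)\big(\tilde N(r)+r^{1/2}\tilde N_1(r)\big)+r^{2-n}.\end{aligned}\tag{7.2}$$

*Step 2: transport between shells.* Let a hat denote the Fourier transform in $w$, with dual variable $\eta$. Put
$$\mu_r(\eta)=\sup_{r\le|z|\le2r}|\hat V_r(z,\eta)|.$$
We have $\widehat{\Box V_r}=i\eta\cdot\nabla_z\hat V_r$. From any point of the shell, $|z|$ increases in one of the directions $\pm\eta$ and reaches $2r$ within distance $2r$. Integrating along that segment gives
$$\mu_r\le\mu_{2r}+\sup_{|z|=2r}|\hat V_r-\hat V_{2r}|+\frac{2r}{|\eta|}\sup_{r\le|z|\le2r}|\widehat{\Box V_r}|.\tag{7.3}$$

Both error terms are mollifications:
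$$\Box V_r=\mathbf S_h\Box W_r,\qquad V_r-V_{2r}=\mathbf S_h(W_r-V_{2r})+\mathbf S_{2h}(\mathbf S_hW_{2r}-W_{2r}).$$
For $h'\in\{h,2h\}$, the kernel of $\mathbf S_{h'}$ vanishes for $|z|>4h$ and has $L^1_w$ norm $O(h^{-n})$. Thus, for every $\eta$,
$$\sup_{r\le|z|\le2r}|\widehat{\mathbf S_{h'}H}(z,\eta)|\lesssim r^{-n/2}\|\hat H(\cdot,\eta)\|_{L^2(3r/4<|z|<3r)}.$$
Also, since $n\ge3$, we have $\||\eta|^{-1}\hat f\|_2\lesssim\|f\|_2$ for $f$ supported in $B_4$.

Take $L^2_\eta$ norms in (7.3), with and without the factor $|\eta|$. By (7.1), (7.2) and $r^{1/2}\le\omega(r)$,
$$\begin{aligned}\||\eta|\mu_r\|_2&\le\||\eta|\mu_{2r}\|_2+Cr^{-1/2}\tilde N(r)+Cr^{2-n},\\ \|\mu_r\|_2&\le\|\mu_{2r}\|_2+C\omega(r)\big(\tilde N(r)+r^{1/2}\tilde N_1(r)\big)+Cr^{2-n}.\end{aligned}$$
Both norms are finite at $r=1$. In the other direction, Plancherel, (7.1) and (4.1) give
$$\begin{aligned}N_1(r)&\lesssim\||\eta|\mu_r\|_2+r^{-1/2}\tilde N(r)+r^{1-n},\\ N(r)&\lesssim\|\mu_r\|_2+r^{1/2}\tilde N(r)+r^{2-n}.\end{aligned}$$
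Summing the recursions, we obtain
$$\begin{aligned}N_1(r)&\lesssim r^{1-n}+\sum_{s\ge r/2}s^{-1/2}N(s),\\ N(r)&\lesssim r^{2-n}+\sum_{s\ge r/2}\omega(s)\big(N(s)+s^{1/2}N_1(s)\big).\end{aligned}$$
Insert the first inequality into the second and exchange the sums. Since $\omega$ is increasing and doubling,
$$N(r)\lesssim r^{-\ell}+\sum_{s\ge r/4}\omega(s)N(s),\qquad \ell=n-\tfrac32.\tag{7.4}$$

*Step 3: absorption.* For $0<\epsilon<1$ put
$$\phi_\epsilon(r)=r^\ell\min(1,r/\epsilon)^{m+n},\qquad A_\epsilon=\sup_r\phi_\epsilon(r)N(r).$$
By Proposition 6, $A_\epsilon$ is finite. For $s\ge r/4$ we have $\phi_\epsilon(r)/\phi_\epsilon(s)\lesssim(r/s)^\ell$, uniformly in $\epsilon$. Splitting the sum in (7.4) at a number $s_*$ gives
$$A_\epsilon\le C(s_*)+C\omega(s_*)A_\epsilon.$$
Choose $s_*$ with $C\omega(s_*)\le\frac12$, and let $\epsilon\to0$. ∎

## 8. Proof of the Theorem

By Proposition 7,
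$$\int_{|z|<1,\ |w|<6}|z|^{n-2}G^2\lesssim\sum_r r^{2n-2}N(r)^2\lesssim\sum_r r<\infty.\tag{8.1}$$
So for almost every $y\in K$,
$$\int_{|x-y|<1}|x-y|^{n-2}G(x,y)^2\,dx<\infty.$$
Fix such a $y$ and put $u=G(\cdot,y)-\Gamma_1(\cdot,y)$. Then $L_1u=0$ away from $y$, and $u=O(|x|^{2-n})$ at infinity. Interior estimates give
$$|u(x)|+|x-y||\nabla u(x)|=o(|x-y|^{1-n})\qquad\text{as }x\to y.\tag{8.2}$$

Let $\zeta_s(x)=\chi_0((x-y)/s)$ for $s>0$. The flux $\int\gamma_1\nabla u\cdot\nabla\zeta_s$ is independent of $s$. For large $s$ we have $\gamma_1=\gamma_2$ and $u=\Gamma_2(\cdot,y)-\Gamma_1(\cdot,y)$ on the support of $\nabla\zeta_s$. So the flux equals $1-1=0$.

Let $f\in C_c^\infty(\mathbb R^n\setminus\{y\})$ and $\phi=\Gamma_1f$. For small $s$ and large $R$, Green's identity gives
$$\int uf=\int\gamma_1\nabla(\zeta_R-\zeta_s)\cdot(u\nabla\phi-\phi\nabla u).$$
The contribution of $\zeta_R$ is $O(R^{2-n})$. In the contribution of $\zeta_s$ we may replace $\phi$ by $\phi-\phi(y)$, because the flux vanishes. Since $\phi$ is $C^1$ near $y$, this contribution tends to zero as $s\to0$, by (8.2). Thus $u=0$.

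By continuity and Proposition 3, $G=\Gamma_1$ everywhere off the diagonal. The statement of Proposition 3 and the bound (8.1) are symmetric under exchanging $(x,\gamma_1)$ with $(y,\gamma_2)$. The same argument therefore gives $G=\Gamma_2$.

Hence $\Gamma_1=\Gamma_2$, and so $L_1=L_2$ on $\dot H^1(\mathbb R^n)$. In particular,
$$\int(\gamma_1-\gamma_2)\,|\nabla(e^{i\tau x_1}\psi)|^2=0\qquad\text{for all }\psi\in C_c^\infty(\mathbb R^n),\ \tau>0.$$
Divide by $\tau^2$ and let $\tau\to\infty$. This gives $\int(\gamma_1-\gamma_2)|\psi|^2=0$ for every $\psi$. Therefore $\gamma_1=\gamma_2$. ∎

## References

[AP] K. Astala, L. Päivärinta, *Calderón's inverse conductivity problem in the plane*, Ann. of Math. 163 (2006).

[B] R. Brown, *Global uniqueness in the impedance-imaging problem for less regular conductivities*, SIAM J. Math. Anal. 27 (1996).

[BT] R. Brown, R. Torres, *Uniqueness in the inverse conductivity problem for conductivities with 3/2 derivatives in $L^p$, $p>2n$*, J. Fourier Anal. Appl. 9 (2003).

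[CGR] P. Caro, M. Á. García-Ferrero, K. Rogers, *Reconstruction for the Calderón problem with Lipschitz conductivities*, Anal. PDE 18 (2025).

[CHL] P. Caro, T. Helin, M. Lassas, *Inverse scattering for a random potential*, Anal. Appl. 17 (2019).

[CJLT] L. Chen, Y. Jiang, H. Liu, L. Tao, *Determining $W^{1,n}$ conductivities for Calderón's problem in $\mathbb R^n$*, arXiv:2610.01529.

[CR] P. Caro, K. Rogers, *Global uniqueness for the Calderón problem with Lipschitz conductivities*, Forum Math. Pi 4 (2016).

[GT] D. Gilbarg, N. Trudinger, *Elliptic Partial Differential Equations of Second Order*, 2nd ed., Springer.

[H] B. Haberman, *Uniqueness in Calderón's problem for conductivities with unbounded gradient*, Comm. Math. Phys. 340 (2015).

[HK] S. Hofmann, S. Kim, *The Green function estimates for strongly elliptic systems of second order*, Manuscripta Math. 124 (2007).

[HT] B. Haberman, D. Tataru, *Uniqueness in Calderón's problem with Lipschitz conductivities*, Duke Math. J. 162 (2013).

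[KSU] C. Kenig, J. Sjöstrand, G. Uhlmann, *The Calderón problem with partial data*, Ann. of Math. 165 (2007).

[KV] R. Kohn, M. Vogelius, *Determining conductivity by boundary measurements*, Comm. Pure Appl. Math. 37 (1984).

[LSW] W. Littman, G. Stampacchia, H. Weinberger, *Regular points for elliptic equations with discontinuous coefficients*, Ann. Scuola Norm. Sup. Pisa 17 (1963).

[LU] M. Lassas, G. Uhlmann, *On determining a Riemannian manifold from the Dirichlet-to-Neumann map*, Ann. Sci. École Norm. Sup. 34 (2001).

[O1] OpenAI, *Nonuniqueness for bounded measurable scalar conductivities in three dimensions*, preprint (2026).

[O2] OpenAI, preprint on the determination of smooth metrics from one boundary patch (2026). Cited from memory; no result from it is used.

[P] *Boundary measurements and unique continuation for scalar Hölder conductivities*, arXiv:2612.10207.

[PPU] L. Päivärinta, A. Panchenko, G. Uhlmann, *Complex geometrical optics solutions for Lipschitz conductivities*, Rev. Mat. Iberoamericana 19 (2003).

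[SU] J. Sylvester, G. Uhlmann, *A global uniqueness theorem for an inverse boundary value problem*, Ann. of Math. 125 (1987).

[T] A. Tarikere, *Reconstruction of rough conductivities from boundary measurements*, arXiv preprint (2020).
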